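\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{prop*}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{defn*}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{Small semigroups with large groups of fractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a two-generated cancellative semigroup of subexponential growth whose group of fractions has exponential growth, answering a question of Grigorchuk. The group is torsion-free, and its growth rate can be made arbitrarily close to that of the free group. It is built from a permutational wreath product whose base group is defined by a coloured graph.
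\end{abstract}

\maketitle

\section{Introduction}

A semigroup is cancellative if each of the equations $xy=xz$ and $yx=zx$ implies $y=z$. The growth function of a finitely generated semigroup counts the elements which are products of at most $n$ generators. Without cancellation there are few restrictions on this function \cite{BZ21}, but cancellative semigroups behave much like groups. If such a semigroup $S$ has subexponential growth, then any two of its elements have a common multiple. By Ore's theorem $S$ then embeds in a group $G=SS^{-1}$, its \emph{group of fractions}. Grigorchuk \cite{G88} extended Gromov's theorem \cite{Gr81} to this setting: a finitely generated cancellative semigroup has polynomial growth exactly when it has a virtually nilpotent group of fractions. See \cite{G26} for a recent discussion of cancellative semigroups in connection with the gap conjecture.

This leads to a basic question, which goes back to Grigorchuk (see \cite{G88} and the survey \cite{G14}). Suppose that $S$ is cancellative and has subexponential growth. Must its group of fractions have subexponential growth too? The answer is positive when $S$ has polynomial growth. It is also positive when $S$ is linear, since $G$ is then virtually nilpotent by a theorem of Okni\'nski and Salwa \cite{OS95}. As far as we know, the general case has remained open. Note that the standard groups of intermediate growth are generated by elements of finite order, and for such generators $S$ and $G$ coincide.

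We show that the answer is negative, and that the growth of $G$ can be almost as large as the number of generators allows.

\begin{thm*}
Let $d\ge2$ and $1<\lambda<2d-1$. There is a torsion-free group $G$, generated by $d$ elements $x_1,\dotsc,x_d$, with the following properties.
\begin{enumerate}
\item For $n\ge 2$, the number of elements of $G$ which are products of at most $n$ of the letters $x_1,\dotsc,x_d$ is at most
\[
\exp\Big(Cn\,e^{-c(\log n)^{1/3}}\Big),
\]
where $c>0$ is absolute and $C=C(d,\lambda)$.
\item For every $n$, the number of elements of $G$ which are products of at most $n$ of the letters $x_1^{\pm1},\dotsc,x_d^{\pm1}$ is at least $\lambda^n$.
\end{enumerate}
In particular, the $x_i$ generate a cancellative semigroup of subexponential growth whose group of fractions, $G$, has exponential growth.
\end{thm*}

The number $2d-1$ is the growth rate of the free group, so the range of $\lambda$ cannot be enlarged. The proof also shows that $G$ contains a free subsemigroup on two generators, although $S$ contains none. We do not claim that the bound in (1) is optimal. A short isoperimetric argument, given in the appendix, shows that it cannot be replaced by $\exp(o(\sqrt n))$. We do not know whether it can be replaced by $\exp(n^\alpha)$ for some $\alpha<1$.

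Here is one more way to read the result. Put $A=\{1,x_1,\dotsc,x_d\}$. By (1), a subsequence of the powers $A^n$ is a F{\o}lner sequence in $G$, a group of exponential growth. This should not be confused with the question of whether \emph{balls} can be F{\o}lner sets in such a group. Our set $A$ is not symmetric, and we have nothing to say about balls.

The construction is described in the coloured-graph language of Amir and Kozma \cite{AK}. One first draws a coloured graph and lets the colours generate a group. The repetitions in the colouring are used to bound the number of group elements, and lamps are added by a permutational wreath product. Our graph has three colours $a$, $b$ and $t$. The first two form a ray, along which $ab$ acts as a conveyor belt that brings a new lamp to the origin at every step. This gives exponential growth. The third colour forms oriented cycles, like those of the bubble groups \cite{KV15}, and $b$ is available to the semigroup only through the letter $bt$. To run the belt one must therefore either use $t^{-1}$, or apply a positive power $t^m$ that goes unnoticed. The cycles are arranged so that every $m>0$ is noticed somewhere, at a place determined by the power of $2$ which divides it. At that place the lamp is sent back.

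Several ingredients come from earlier work. Our base group is a spinal group in the sense of \cite{BS01}, but with an infinite directed part. The Grigorchuk groups which contain a belt of this kind were studied by Erschler \cite{E04}, and permutational wreath products over Grigorchuk groups by Bartholdi and Erschler \cite{BE12,BE17}. The merging argument in \S\ref{sec:towers} is a version of Grigorchuk's contraction argument \cite{G84}, and counting passages across pieces of a Schreier graph is the method of \cite{BNZ}. Torsion is removed as in \cite{G85}. Amenable groups of nearly maximal growth rate were first constructed in \cite{AGG05}. What is added here is a contraction that holds for all positive words and fails for words with inverses.

\section{Preliminaries}

\subsection{Growth and semigroup preliminaries}

Let $A$ be a finite generating set of a group $G$ with $1\in A$. A \emph{positive word} is a word in the letters of $A$, so $A^n$ is the set of elements represented by positive words of length at most $n$. The \emph{growth rate} of $G$ is
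\[
\gr(G,A)=\lim_{n\to\infty}|(A\cup A^{-1})^n|^{1/n}.
\]
By submultiplicativity the limit exists and equals the infimum. Hence the ball $(A\cup A^{-1})^n$ has at least $\gr(G,A)^n$ elements for every $n$.

A subsemigroup of a group is always cancellative. The following standard fact identifies its group of fractions.

\begin{lem}\label{lem:ore}
Assume $|A^n|^{1/n}\to1$, and let $S=\bigcup_nA^n$. Then $G=SS^{-1}$.
\end{lem}
\begin{proof}
Let $s,s'\in A^\ell$. For large $n$ we have $|A^{\ell n}|<2^n$, so two different words of length $n$ in $s$ and $s'$ have the same value. Cancelling their common prefix gives $su=s'u'$ with $u,u'\in S$, that is, $s^{-1}s'=uu'^{-1}$. Thus $S^{-1}S\subset SS^{-1}$, and so $SS^{-1}$ is a subgroup. It contains $A$.
\end{proof}

The letters $C$ and $c$ stand for positive constants whose values may differ between occurrences. The constants $c$ are absolute, while $C$ may depend on the group and its generators. Logarithms are natural unless a base is shown.

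\subsection{Coloured graphs and permutational wreath products}

Groups act from the right, and $x.g$ is the image of the point $x$ under $g$. We think of a set $X$ with a few given permutations as a coloured graph, with an edge of colour $g$ from $x$ to $x.g$. A fixed point of $g$ carries a loop of that colour.

Let $H$ be a transitive group of permutations of $X$, let $o\in X$ and let $W$ be a group. Both $H$ and $W$ act on $X\times W$, by
\[
(x,w).h=(x.h,w),\qquad
(x,w).w'=\begin{cases}(x,ww')&x=o,\\(x,w)&x\ne o.\end{cases}
\]
Together they generate the permutational wreath product $W\wr_XH$. One may picture a particle at each vertex, carrying a lamp with values in $W$. The group $H$ moves the particles, and $W$ changes the lamp of whichever particle is at $o$.

\begin{lem}\label{lem:belt}
Let $u\in H$ be such that the points $o.u^j$, $j\in\Z$, are distinct. Then the element $uw_1uw_2\dotsm uw_n$ of $W\wr_XH$ determines $w_1,\dotsc,w_n\in W$.
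\end{lem}
\begin{proof}
The particle which starts at $o.u^{-j}$ is at $o$ after the $j^{\mathrm{th}}$ application of $u$, and after no other. So the element maps $(o.u^{-j},1)$ to $(o.u^{n-j},w_j)$.
\end{proof}

\section{Towers of cyclic covers}\label{sec:towers}

In this section we build the graph and study how positive words move particles on it. Fix a finitely generated torsion-free nilpotent group $W$ with a finite generating set $T$. The reader may take $W=\Z$ until \S\ref{sec:rates}. Let
\[
B=W\times\Z^2,
\]
and let $b$ and $t$ be the standard generators of $\Z^2$. Let $a$ generate another infinite cyclic group. All our graphs are sets with an action of the free product $\langle a\rangle*B$, and our positive letters are
\[
A=\{1,a,t,bt\}\cup T.
\]

For every integer $s\ge0$ we define a surjective homomorphism from $B$ to a cyclic group, which we call the homomorphism of \emph{type} $s$:
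\[
wb^et^m\longmapsto
\begin{cases}
e \bmod 2& s=0,\\
2^{s-1}e+m\bmod 2^s& s\ge1.
\end{cases}
\]
Each of them sends $b$ to the element of order two. The elements of $B$ that are available to positive words behave differently.

\begin{lem}\label{lem:kill}
Let $w\in W$ and $0\le e\le m<2^k$. Then $wb^et^m$ is in the kernel of the homomorphism of type $s$ for some $0\le s\le k$.
\end{lem}
\begin{proof}
If $e$ is even take $s=0$. If $e$ is odd then $m\ge1$, so $m$ is an odd multiple of $2^v$ for some $v<k$. Take $s=v+1$. Both $2^ve$ and $m$ are congruent to $2^v$ modulo $2^{v+1}$, so their sum is congruent to $0$.
\end{proof}

List the types in the order
\[
0,0,1;\qquad0,0,1,2;\qquad0,0,1,2,3;\qquad\dotsc
\]
We call the $k^{\mathrm{th}}$ group of terms, $0,0,1,\dotsc,k$, \emph{round} $k$. Let $\varphi_i:B\to\Z/q_i$, $i=0,1,2,\dotsc$, be the corresponding sequence of homomorphisms.

\begin{defn}\label{def:X}
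We define finite graphs $X_i$, each with a \emph{root} $o_i$ and a \emph{tip} $r_i$. Let $X_0=\{o_0,r_0\}$, where $a$ exchanges the two points and $B$ acts trivially. Given $X_i$, let $X_{i+1}=X_i\times\Z/q_i$, and for $g\in B$ put
\[
(x,z).a=(x.a,z),\qquad
(x,z).g=\begin{cases}(x,z+\varphi_i(g))&x=r_i,\\(x.g,z)&x\ne r_i.\end{cases}
\]
The new root and tip are $o_{i+1}=(o_i,0)$ and $r_{i+1}=(o_i,q_i/2)$.
\end{defn}

By induction $o_i$ and $r_i$ are distinct and fixed by $B$, so the formula does define an action of $B$. We call $z$ the \emph{sheet} of $(x,z)$. In words, $X_{i+1}$ consists of $q_i$ copies of $X_i$, glued at their tips. Opposite tips are joined by an edge of colour $b$ and, unless the type is $0$, all the tips lie on one cycle of colour $t$. The projection $X_{i+1}\to X_i$ commutes with the action. Both the root and the tip of $X_{i+1}$ project to the \emph{root} of $X_i$.

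Let $X$ be the set of sequences $(x,z_0,z_1,\dotsc)$ with $x\in X_0$ and $z_i\in\Z/q_i$, in which only finitely many $z_i$ are nonzero. Let $o=(o_0,0,0,\dotsc)$. Truncation maps $X$ onto each $X_i$, and a sequence has at most one truncation which is a tip. So the actions on the $X_i$ combine to a transitive action on $X$, in which $B$ fixes $o$ and $W$ acts trivially.

\begin{lem}\label{lem:ray}
The points $o.(ab)^j$, $j\in\Z$, are distinct.
\end{lem}
\begin{proof}
Both $a$ and $b$ act on $X_i$ as involutions. We claim that their edges form a simple path with $2^{i+1}$ vertices from $o_i$ to $r_i$, with a loop of colour $b$ at each end. This is clear for $i=0$. In $X_{i+1}$, the copies of the path in the sheets $0$ and $q_i/2$ are joined at their tips by an edge of colour $b$, which proves the claim. On such a path $ab$ acts as a single cycle. Hence $o.(ab)^j=o$ implies that $2^{i+1}$ divides $j$ for every $i$.
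\end{proof}

For the rest of the section fix a positive word $g_1\dotsm g_n$. The \emph{particle} $p\in X_i$ is at the vertex $p.g_1\dotsm g_\tau$ at time $\tau\in\{0,\dotsc,n\}$. At each time there is exactly one particle at the root and exactly one at the tip.

\begin{defn}
Two times belong to the same \emph{root block} of $X_i$ if the same particle is at $o_i$ at both times, and it does not visit $r_i$ between them. \emph{Tip blocks} are defined by exchanging the roles of $o_i$ and $r_i$. The \emph{value} of a block $I$ is the element
\[
\prod_{\tau\in I,\ \tau<n,\ g_{\tau+1}\ne a}g_{\tau+1}\in B,
\]
where the product is taken in increasing order of $\tau$. We write $N_i$ for the number of root blocks of $X_i$.
\end{defn}

Thus the root blocks form one partition of $\{0,\dotsc,n\}$ and the tip blocks form another. The blocks of a given particle follow one another in time, root blocks alternating with tip blocks. Since the word is positive, every value has the form $wb^et^m$ with $0\le e\le m$. The exponents $m$ of all the root blocks sum to at most $n$. We write $\varphi_j(I)$ for the image of the value of $I$ under $\varphi_j$. This quantity is additive over disjoint unions of blocks.

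\begin{lem}\label{lem:merge}
Every root block of $X_i$ is contained in a root block of $X_{i+1}$, and also in a tip block of $X_{i+1}$. In particular $N_{i+1}\le N_i$.
\end{lem}
\begin{proof}
Suppose that a particle of $X_i$ is at $o_i$ at times $\tau<\tau'$ and avoids $r_i$ between them. None of the particles of $X_{i+1}$ above it changes its sheet during this period. The one in sheet $0$ is at $o_{i+1}$ at both times and avoids $r_{i+1}$. The one in sheet $q_i/2$ is at $r_{i+1}$ at both times and avoids $o_{i+1}$.
\end{proof}

\begin{lem}\label{lem:drop}
For $i\ge1$ let $Z_i$ be the number of root blocks $I$ of $X_{i-1}$ with $\varphi_i(I)=0$. Then
\[
N_{i+1}\le N_{i-1}-Z_i+|X_{i+1}|.
\]
\end{lem}
\begin{proof}
At most $|X_{i+1}|$ root blocks of $X_{i+1}$ are the last root block of their particle. Consider any other root block of $X_{i+1}$, and let $\tau$ be its last time. After $\tau$ its particle visits $r_{i+1}$, and it does so before returning to $o_{i+1}$.

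Project this particle to $X_i$. The projection is at $o_i$ at time $\tau$, and again at the time of the visit to $r_{i+1}$. Let $\tau'$ be its first return to $o_i$ after $\tau$. At time $\tau'$ the original particle has not yet returned to $o_{i+1}$, so its sheet is no longer $0$. Sheets change only above $r_i$. Hence the projection visited $r_i$ between $\tau$ and $\tau'$. These visits form one tip block $J$ of $X_i$, and the change of sheet is $\varphi_i(J)$. So $\varphi_i(J)\ne0$.

The block $J$ determines $\tau$, which is the last time before $J$ at which its particle is at $o_i$. It therefore determines the block we started with, and we get
\[
N_{i+1}\le|X_{i+1}|+\#\{\text{tip blocks $J$ of $X_i$ with }\varphi_i(J)\ne0\}.
\]
By lemma \ref{lem:merge}, each such $J$ is a union of root blocks of $X_{i-1}$. By additivity one of these has $\varphi_i\ne0$. There are $N_{i-1}-Z_i$ root blocks of $X_{i-1}$ with this property, and different $J$ are disjoint.
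\end{proof}

Let $Y_k$ be the graph $X_i$ reached after $k$ complete rounds, with $Y_0=X_0$. Round $k$ multiplies the number of vertices by $2^{2+k(k+1)/2}$, so for $k\ge1$,
\begin{equation}\label{eq:size}
\log_2|Y_k|=1+2k+\tfrac16k(k+1)(k+2)\le4k^3.
\end{equation}

\begin{lem}\label{lem:few}
For every positive word of length $n$ and every $k\ge0$, the number of root blocks of $Y_k$ is at most $2(3/4)^kn+|Y_k|$.
\end{lem}
\begin{proof}
Denote this number by $M_k$. Fix $k\ge1$ and write $Y_{k-1}=X_j$, so that $Y_k=X_{j+k+2}$. The homomorphisms $\varphi_{j+1},\dotsc,\varphi_{j+k+1}$ have types $0,\dotsc,k$. Put
\[
D=M_{k-1}-M_k=N_j-N_{j+k+2},\qquad Z=\sum_{i=j+1}^{j+k+1}Z_i.
\]
We estimate $Z$ in two ways. First, sum lemma \ref{lem:drop} over this range of $i$. The $N_i$ are non-increasing and the sizes $|X_i|$ at least double at each step, so
\[
Z\le N_j+N_{j+1}-N_{j+k+1}-N_{j+k+2}+2|Y_k|\le2D+2|Y_k|.
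\]

Next, by lemma \ref{lem:merge} the root blocks of $Y_k$ are unions of root blocks of $Y_{k-1}$. A union of $h\ge2$ blocks contributes $h-1\ge h/2$ to $D$. Hence at least $M_{k-1}-2D$ root blocks of $Y_{k-1}$ remain unchanged throughout the round. At most $2^{-k}n$ of them have a value $wb^et^m$ with $m\ge2^k$. By lemma \ref{lem:kill}, each of the others is counted by some $Z_i$ in our range. Thus
\[
Z\ge M_{k-1}-2D-2^{-k}n.
\]
Comparing the two estimates gives $4D\ge M_{k-1}-2^{-k}n-2|Y_k|$, that is,
\[
M_k\le\tfrac34M_{k-1}+2^{-k-2}n+\tfrac12|Y_k|.
\]
We have $M_0\le n+1$, $|Y_0|=2$ and $|Y_{k-1}|\le|Y_k|/8$. Induction on $k$ now gives
\[
M_k\le2(3/4)^kn-2^{-k}n+|Y_k|.\qedhere
\]
\end{proof}

\section{Proof of the theorem}

Let $H$ be the group of permutations of $X$ generated by the colours $a$, $b$ and $t$. The group $W\wr_XH$ is already a counterexample, but it has torsion. To remove the torsion we let the same generators operate some counters as well.

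\begin{defn*}
Let
\[
\Omega=(X\times W)\ \sqcup\ \Z\ \sqcup\ \bigsqcup_{i\ge0}(X_i\times\Z^2).
\]
We let $a$ and $B$ act on $\Omega$ as follows.
\begin{itemize}
\item On $X\times W$ they act as in $W\wr_XH$.
\item On $\Z$, the generator $a$ adds $1$ and $B$ acts trivially.
\item On $X_i\times\Z^2$ they act on the first coordinate as in definition \ref{def:X}. In addition, $wb^et^m$ adds $(e,m)$ to the second coordinate if the first coordinate is $r_i$.
\end{itemize}
Let $K$ be the group of permutations of $\Omega$ generated by $a$ and $B$. We regard $A$ as a subset of $K$. It generates $K$, because $b=(bt)t^{-1}$.
\end{defn*}

\begin{lem}\label{lem:torsion}
The group $K$ is torsion-free.
\end{lem}
\begin{proof}
Let $g\in K$ have finite order. It acts on $\Z$ by a translation, which must be trivial. So the exponent sum of $a$ in $g$ is zero, and $g$ acts trivially on $X_0$. Suppose that $g$ acts trivially on $X_i$. Then it translates each set $\{x\}\times\Z^2$, and these translations are trivial too. The action on $X_{i+1}$ is a quotient of the action on $X_i\times\Z^2$, by the map which applies $\varphi_i$ to the second coordinate. Hence $g$ acts trivially on $X_{i+1}$.

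By induction $g$ acts trivially on every $X_i\times\Z^2$, and therefore on $X$. It then acts on each set $\{x\}\times W$ as right multiplication by an element of finite order of $W$. Since $W$ is torsion-free, $g=1$.
\end{proof}

The next lemma is where we use the repetitions in the colouring. The infinite graph is made of identical copies of $X_i$, which communicate only through their roots and tips.

\begin{lem}\label{lem:count}
Let $n\ge2$ and $i\ge0$ satisfy $|X_i|\le n$. Let $E\ge|X_i|$ be an integer such that every positive word of length $n$ has at most $E$ blocks in $X_i$, counting both root and tip blocks. Then
\[
\log|A^n|\le C|X_i|\log n+CE\log(2+n/E).
\]
\end{lem}
\begin{proof}
Let $\Omega'\subset\Omega$ be the union of $X\times W$ and the sets $X_j\times\Z^2$ with $j\ge i$. Separating the coordinate in $X_i$ from the remaining ones, we write $\Omega'=X_i\times F$. The generator $a$ never changes the coordinate in $F$. An element of $B$ can change it only at $o$ or at a tip $r_j$ with $j\ge i$, and all these vertices lie above $o_i$ or $r_i$. So $B$ has one action on $F$ above $o_i$ and another above $r_i$, and it leaves the coordinate in $F$ unchanged everywhere else.

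Consequently, a word acts on $(p,f)\in X_i\times F$ by moving $p$ in $X_i$, and applying to $f$ the values of the blocks of the particle $p$, in chronological order. Root blocks use the first action and tip blocks use the second. The action of a positive word of length $n$ on $\Omega'$ is thus determined by the following data.
\begin{enumerate}
\item Its permutation of $X_i$. There are at most $n^{|X_i|}$ possibilities.
\item For every particle, the number of its blocks and the kind of the first one. There are at most $2^{E+|X_i|}\cdot2^{|X_i|}\le8^E$ possibilities.
\item The values of all the blocks.
\end{enumerate}
To count the last item, let $\ell_1,\dotsc,\ell_E$ be the numbers of letters in the values, with zeros added if there are fewer than $E$ blocks. Each time lies in two blocks, so $\sum\ell_h\le2n$. There are at most $\binom{2n+E}{E}\le(e(1+2n/E))^E$ such sequences. The group $B$ is nilpotent, hence of polynomial growth, so there are at most $(\ell+1)^C$ products of $\ell$ letters. By the inequality between the arithmetic and geometric means,
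\[
\prod_{h=1}^E(\ell_h+1)^C\le(1+2n/E)^{CE}.
\]

It remains to describe the action on $\Omega\setminus\Omega'$. There are at most $n+1$ possibilities for the translation of $\Z$. For $j<i$, the permutation of $X_j$ is determined by that of $X_i$, and each particle of $X_j$ adds an element of $\{0,\dotsc,n\}^2$ to its counter. Since $\sum_{j<i}|X_j|\le|X_i|$, this gives at most $(n+1)^{2|X_i|}$ possibilities. Multiplying all the bounds proves the lemma.
\end{proof}

\begin{thm}\label{thm:K}
The group $K$ is torsion-free, and for $n\ge2$,
\[
\log|A^n|\le Cn\,e^{-c(\log n)^{1/3}}.
\]
On the other hand, for $w_1,\dotsc,w_n\in W$ the element $abw_1\,abw_2\dotsm abw_n$ of $K$ determines $w_1,\dotsc,w_n$. In particular, $K$ has exponential growth whenever $W$ is nontrivial.
\end{thm}
\begin{proof}
The first claim is lemma \ref{lem:torsion}, and the last follows from lemmas \ref{lem:belt} and \ref{lem:ray}. For the upper bound we may assume $n\ge2^8$. Let
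\[
k=\Big\lfloor\big(\tfrac18\log_2n\big)^{1/3}\Big\rfloor\ge1.
\]
By \eqref{eq:size} we have $|Y_k|\le2^{4k^3}\le\sqrt n$. Since $(4/3)^k\le2^{4k^3}$, also $\sqrt n\le(3/4)^kn$.

Root and tip blocks alternate for every particle, so the number of tip blocks of $Y_k$ exceeds the number of root blocks by at most $|Y_k|$. By lemma \ref{lem:few}, a positive word of length $n$ therefore has at most
\[
4(3/4)^kn+3|Y_k|\le7(3/4)^kn
\]
blocks in $Y_k$. Applying lemma \ref{lem:count} with $E=\lceil7(3/4)^kn\rceil$ we get
\[
\log|A^n|\le C\sqrt n\log n+Ck(3/4)^kn\le Cn\,e^{-c(\log n)^{1/3}}.\qedhere
\]
\end{proof}

\subsection{Attainable growth rates}\label{sec:rates}

Together with lemma \ref{lem:ore}, theorem \ref{thm:K} answers the question. We still have to reduce the number of generators to $d$ and raise the growth rate above $\lambda$. For this we let each lamp record a long word of the free group.

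Let $\mathbb F$ be the free group on $x_1,\dotsc,x_d$, and write $x=x_1$ and $y=x_2$. The \emph{height} of a word is the exponent sum of $x$ in it.

\begin{lem}\label{lem:words}
For every $m\ge3$ there is a set $\mathcal U$ of reduced words of length $2m^2$ such that every $u\in\mathcal U$ has height $0$, all its prefixes have height in $[-m,m]$, and
\[
|\mathcal U|\ge\bigg(\frac{(2d-1)^{m-3}}{2m+1}\bigg)^{2m}.
\]
\end{lem}
\begin{proof}
There are at least $(2d-1)^{m-3}$ reduced words of length $m$ which begin and end with $y$. Some set $U$ containing at least a fraction $1/(2m+1)$ of them consists of words of equal height. Let $U'$ be obtained from $U$ by exchanging $x$ and $x^{-1}$, and take $\mathcal U=(UU')^m$. No cancellation occurs in these products. A word in $UU'$ has height $0$ and length $2m$, so its prefixes have height in $[-m,m]$.
\end{proof}

Fix $m$. The elements $x^jx_ix^{-j}$ with $|j|\le m$ and $2\le i\le d$ freely generate a subgroup of $\mathbb F$, and this subgroup contains $\mathcal U$. By the theorem of Magnus, the lower central series of a free group has trivial intersection, and the quotients by its terms are torsion-free. So our subgroup has a torsion-free nilpotent quotient $W$ into which $\mathcal U$ injects. Denote the quotient map by $u\mapsto\bar u$, and let $T$ be the image of the free generators. From now on $K$, $A$ and $\Omega$ are those constructed from this $W$ and $T$.

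We define labels $\kappa_i(j)\in A$ for $2\le i\le d$ and $j\in\Z$, periodic in $j$ with period $2m+4$. For $|j|\le m$ let $\kappa_i(j)$ be the image of $x^jx_ix^{-j}$ in $W$. Let
\[
\kappa_2(m+1)=a,\qquad\kappa_2(m+2)=bt,\qquad\kappa_2(m+3)=t,
\]
and let the remaining labels in the period be $1$. Let $G$ be the group of permutations of $\Z\times\Omega$ generated by
\[
(j,\xi).x_1=(j+1,\xi),\qquad(j,\xi).x_i=(j,\xi.\kappa_i(j))\quad(2\le i\le d).
\]
Every element of $G$ has the form $(j,\xi)\mapsto(j+h,\xi.k_j)$, where $h\in\Z$ and $(k_j)$ is a sequence in $K$ of period $2m+4$. If the element has finite order then $h=0$ and each $k_j$ has finite order. So $G$ is torsion-free by theorem \ref{thm:K}.

For a product of at most $n$ of the letters $x_1,\dotsc,x_d$ we have $0\le h\le n$, and $k_j\in A^n$ for all $j$. The number of such products is therefore at most $(n+1)|A^n|^{2m+4}$. Theorem \ref{thm:K} now gives property (1), and lemma \ref{lem:ore} shows that $G$ is the group of fractions.

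For property (2), consider the word
\[
v=x^{m+1}\,y\,x\,y\,x\,y^{-1}\,x^{-m-3},
\]
of length $2m+9$. It preserves $\{0\}\times\Omega$ and acts on it as $a\cdot bt\cdot t^{-1}=ab$. A word $u\in\mathcal U$ also preserves $\{0\}\times\Omega$, and acts on it as $\bar u$. So for $u_1,\dotsc,u_n\in\mathcal U$, the element $vu_1\dotsm vu_n$ acts on this set as $ab\bar u_1\dotsm ab\bar u_n$. By theorem \ref{thm:K} these $|\mathcal U|^n$ elements are distinct. (Since $v$ acts in the same way in all of them and $ab$ has infinite order on $X$, the elements $vu$ even generate a free semigroup.) Each of them has length at most $n(2m^2+2m+9)$. By lemma \ref{lem:words}, the growth rate of $G$ with respect to $x_1,\dotsc,x_d$ is at least
\[
\bigg(\frac{(2d-1)^{m-3}}{2m+1}\bigg)^{2m/(2m^2+2m+9)}.
\]
This tends to $2d-1$ as $m\to\infty$, so it exceeds $\lambda$ when $m$ is large. The theorem is proved.\qed

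\section*{Appendix: a remark on semigroups of very slow growth}

We show that every example as in the theorem has growth at least $\exp(c'\sqrt n)$ for some $c'>0$. The argument is the one behind the isoperimetric inequality of Coulhon and Saloff-Coste \cite{CS93}, and we make no claim of novelty for it.

\begin{prop*}
Let $A$ be a finite generating set of a group $G$, with $1\in A$. If $\liminf_n n^{-1/2}\log|A^n|=0$, then $G$ has subexponential growth.
\end{prop*}
\begin{proof}
We may assume that $G$ is nontrivial. Let $h=\log|A^{2n}|$, and let $n$ tend to infinity along a sequence on which $h=o(\sqrt n)$. There is some $r\in[n,2n)$ with
\[
|A^{r+1}|\le e^{h/n}|A^r|\le(1+2h/n)|A^r|.
\]
Put $F=A^r$. For $g\in A$ we have
\begin{equation}\label{eq:folner}
|Fg^{-1}\setminus F|=|Fg\setminus F|\le|A^{r+1}|-|A^r|\le\frac{2h}{n}|F|.
\end{equation}
So $|Fg\cap F|\ge|F|/2$ for every $g$ in the ball of radius $R=\lfloor n/(4h)\rfloor$. Since $\sum_{g\in G}|Fg\cap F|=|F|^2$, this ball has at most $2|F|\le2e^h$ elements. Hence
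\[
\log\gr(G,A)\le\frac{h+\log2}{R}=O\Big(\frac{h^2}{n}\Big)\longrightarrow0.\qedhere
\]
\end{proof}

The estimate \eqref{eq:folner} needs only $h=o(n)$. It therefore also proves the statement about F{\o}lner sets made in the introduction.

\end{document}
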